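\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathsf A}
\newcommand{\fA}{\mathfrak A}
\newcommand{\I}{\mathscr I}
\newcommand{\DD}{\mathscr D}
\newcommand{\cO}{\mathcal O}
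\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Prk}{\mathrm{Pr}^k}
\newcommand{\PrZ}{\mathrm{Pr}^k_{\Z}}
\newcommand{\hL}{\hat L_k}
\newcommand{\la}{\lambda}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

\title[Admissible affine VOAs in every genus]{Vector Bundles and a Verlinde Formula in Every Genus for Admissible Affine Vertex Operator Algebras}
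\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sheaves of coinvariants of ordinary modules over a simple affine vertex operator algebra $L_k(\g)$ at an admissible level are vector bundles in genus zero and one, but they need not be coherent in genus two. We obtain a theory in every genus by letting the $G$-bundle vary and taking the constant term. For arbitrary admissible highest-weight modules, the constant term is a vector bundle on $\Mb_{g,n}$ placed in a single cohomological degree. It carries a projectively flat logarithmic connection and factorizes along the boundary over all admissible weights. For ordinary modules it equals the sheaf of coinvariants in genus zero, and over the universal Jacobian it is a subsheaf of the coinvariants in every genus. We compute its rank. For simply-laced $\g$, its Euler characteristic is the Verlinde number of the Kac--Wakimoto $S$-matrix, and the negative Verlinde numbers come from bundles in odd degree.
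\end{abstract}
\maketitle

\section{Introduction}

The coinvariants of a strongly rational vertex operator algebra (VOA) form vector bundles on the moduli stacks $\Mb_{g,n}$. These bundles carry projectively flat connections, they factorize along the boundary, and the Verlinde formula gives their ranks \cite{TUY,DGT}. The simple affine VOA $L_k(\g)$ at an admissible level has long been known to possess one ingredient of such a theory. Kac and Wakimoto \cite{KW} found a finite set $\Prk$ of admissible weights such that the characters of the modules $\hL(\la)$, $\la\in\Prk$, span a representation of $SL_2(\Z)$. However, the Verlinde formula applied to their $S$-matrix returns negative integers \cite{KS}, so it cannot be computing dimensions of coinvariants.

Low genus has recently been understood. Alekseev and Liu proved that the coinvariants of ordinary modules form vector bundles on $\Mb_{0,n}$ \cite{ALa} and on $\Mb_{1,n}$ \cite{ALb}. Arakawa, van Ekeren and Li \cite{AvEL} showed that the conformal blocks associated with line bundles on an elliptic curve have dimension $|\Prk|$. The direct extension to higher genus is false: the coinvariants of $L_{-1/2}(\mathfrak{sl}_2)$ are not coherent on $\Mb_{2,1}$ \cite[Remark 5.10]{ALb}. A theory in all genera, as asked for in \cite[Section 7.4]{ALa}, therefore needs a different object.

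Let $G$ be the simply connected group of $\g$ and let $TN$ be a Borel subgroup. When the $G$-bundle on the curve varies, the coinvariants of $\hL(\la_1),\dots,\hL(\la_n)$ form a twisted $D$-module $\VV$ on the stack of $G$-bundles framed at the marked points. Framed $N$-bundles form an affine space $\cN$, with a map $i$ to this stack. The \emph{constant term} is the de Rham cohomology of the derived restriction,
\[
\EE=R\Gamma_{\mathrm{dR}}(\cN,Li^*\VV).
\]
As the curve varies, its cohomology forms a graded sheaf $\EE_{g,n}(\la_\bullet)$ on $\Mb_{g,n}$. In the next statement, $\mu\mapsto\mu^\dagger$ is an involution of $\Prk$ that extends duality of ordinary modules, and $d_\mu$ is the number of positive roots that are not integral for $\mu$; see \eqref{eq:dagger}.

\begin{thmalph}[Theorems \ref{thm:fact}, \ref{thm:free}, \ref{thm:rank} and Proposition \ref{prop:conn}]\label{thm:A}
Let $\g$ be a complex simple Lie algebra, let $k$ be admissible, let $2g-2+n>0$, and let $\la_1,\dots,\la_n\in\Prk$. Then $\EE_{g,n}(\la_\bullet)$ is a vector bundle on $\Mb_{g,n}$ placed in a single cohomological degree. It has a projectively flat connection with logarithmic poles along the boundary, and it satisfies propagation of vacua. Its pullback along the gluing map $\Mb_{g-1,n+2}\to\Mb_{g,n}$ is
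\[
\bigoplus_{\mu\in\Prk}\EE_{g-1,n+2}(\la_\bullet,\mu,\mu^\dagger)[-d_\mu],
\]
and the analogous formula holds at separating nodes.
\end{thmalph}

Write $\kappa=k+h^\vee=p/q$ in lowest terms. Let $P$ and $\check P$ be the weight and coweight lattices, and put $\Gamma=(P+\kappa\check P)/P$. The ordinary modules are indexed by $\PrZ=\Prk\cap P$. For $\nu_i\in\PrZ$, let $N_g(\nu_\bullet)$ be the multiplicity of the unit in the element $[\nu_1]\cdots[\nu_n]\big(\sum_\nu[\nu][\nu^\dagger]\big)^g$ of their fusion ring.

\begin{thmalph}[Theorems \ref{thm:rank} and \ref{thm:verlinde}]\label{thm:B}
For ordinary weights, $\EE_{g,n}(\nu_\bullet)$ lies in degree zero and has rank $|\Gamma|^gN_g(\nu_\bullet)$. If $\g$ is simply laced and $S$ is the Kac--Wakimoto matrix, then for all $\la_1,\dots,\la_n\in\Prk$,
\begin{equation}\label{eq:verlinde}
\sum_j(-1)^j\rk\EE^j_{g,n}(\la_\bullet)=\sum_{\mu\in\Prk}S_{0\mu}^{\,2-2g}\prod_{i=1}^n\frac{S_{\la_i\mu}}{S_{0\mu}}.
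\end{equation}
\end{thmalph}

The third result compares these bundles with the usual coinvariants. Let $\mathcal J_{g,n}$ be the stack of stable pointed curves together with a $T$-bundle that has degree zero on every component.

\begin{thmalph}[Section \ref{sec:compare}]\label{thm:C}
Let $\g$ be simple, let $k$ be admissible, and let $\nu_1,\dots,\nu_n$ be ordinary.
\begin{enumerate}
\item $\EE_{0,n}(\nu_\bullet)$ is the bundle of coinvariants of \cite{ALa}.
\item In every genus, $\EE_{g,n}(\nu_\bullet)$ extends to a vector bundle on $\mathcal J_{g,n}$ which is canonically a subsheaf of the sheaf of coinvariants on $\mathcal J_{g,n}$.
\item On every smooth curve, the derived fiber of $\VV$ at the trivial bundle is finite-dimensional and has Euler characteristic $|\Gamma|^gN_g(\nu_\bullet)$. Its degree-zero part is the usual space of coinvariants.
\end{enumerate}
\end{thmalph}

\subsection{Outline of the proof}

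\textbf{Coherence.} The torus $T$ acts on $\cN$ and on its conormal directions with weights of one sign, while it acts on $\EE$ through a single weight. Coherence of $\EE$ then depends only on the $T$-fixed points of the characteristic variety of $\VV$. These are Higgs fields that are both nilpotent and $\h$-valued, so they vanish. This is an instance of hyperbolic localization \cite{Br,DG}. Constant terms of Kac--Moody localizations are also studied, for a different purpose, in \cite{GLC}.

\textbf{Factorization.} Coinvariants at a node involve the Zhu algebra $\A$, whose infinite-dimensional blocks are not sums of products of a left and a right module. The constant term does not change when $\A$ is replaced by its local cohomology with respect to $\n$. We show that this local cohomology is such a sum, namely $\bigoplus_\mu L(\mu)\boxtimes L(\mu^\dagger)[-d_\mu]$.

\textbf{Smoothing.} We apply the sewing construction of \cite{TUY,DGK} over the whole stack of $G$-bundles, using the strong identity elements constructed in \cite{ALb}. It shows that $\EE$ is constant over every Artinian base.

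\textbf{Fusion rules.} The same local cohomology argument, applied to affine simple roots, replaces each admissible module by a spectral flow of an ordinary module, up to a shift. It is a form of the twisting functors applied to admissible modules in \cite{A14}. Spectral flow can then be moved from one marked point to another.

\subsection{Consequences}

For simply-laced $\g$ and ordinary weights, $\EE_{g,n}(\nu_\bullet)$ has rank $q^{g\rk\g}$ times the rank of the classical Verlinde bundle of level $p-h^\vee$. Its monodromy is a projective representation of the mapping class group of that dimension. By Theorem \ref{thm:C}, the same number bounds from below the generic rank of the coinvariants on $\mathcal J_{g,n}$. In genus one the bound is attained (Lemma \ref{lem:low}), in agreement with \cite{AvEL}.

For example, let $\g=\mathfrak{sl}_2$ and $k=-4/3$, so that $\Prk=\{0,-\frac23\omega,-\frac43\omega\}$. The vacuum gives a bundle of rank $3^g$ on $\Mb_g$. Moreover $\EE_{0,3}(0,-\frac23\omega,-\frac43\omega)=\C[1]$, which accounts for a Verlinde coefficient equal to $-1$. For $\mathfrak{sl}_2$, Ridout \cite{Ri} and Creutzig and Ridout \cite{CR} explained such signs by identifying the Kac--Wakimoto ring with a quotient of the Grothendieck ring in which relaxed modules vanish. That explanation guided our construction. The constant term realizes it by a functor, in every rank and genus.

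\section{Preliminaries}

\subsection{Admissible weights}

We use the notation of \cite{ALa} and identify $\h$ with $\h^*$ by the normalized form. We write $\circ$ for the dot action and $\hat\la=\la+k\Lambda_0$. A weight is \emph{dominant regular} if $\langle\la+\rho,\alpha^\vee\rangle\notin\Z_{\le0}$ for all positive real roots $\alpha$. Let $\overline W=W\ltimes\check P$ be the extended affine Weyl group, with length function $\ell$. The set $\Prk$ consists of the $\la$ such that $\hat\la$ is dominant regular and its integral root system is $\overline W$-conjugate to that of $k\Lambda_0$. Let $\widehat W_k\supset W$ be the integral Weyl group of $k\Lambda_0$.

For $w\in\overline W$ and $\la\in\Prk$, the weight $w\circ\hat\la$ has a unique dominant conjugate under its integral Weyl group. Denote its finite part by $w*\la$. This defines an action of $\overline W$ on $\Prk$. Every orbit contains an ordinary weight, and $\widehat W_k$ fixes the ordinary weights. For $\beta\in\check P$ we have $t_\beta*\la\in\la+\kappa\beta+P$. Hence, if $\beta\mapsto\kappa\beta$ maps a subset $\Sigma\subset\check P$ bijectively onto $\Gamma$, then
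\begin{equation}\label{eq:param}
\Sigma\times\PrZ\longrightarrow\Prk,\qquad(\beta,\nu)\longmapsto t_\beta*\nu,
\end{equation}
is a bijection.

Let $\mu$ be dominant regular for $\g$, with integral Weyl group $W(\mu)$ and positive integral roots $\Delta_+(\mu)$. Put
\begin{equation}\label{eq:dagger}
\mu^\dagger=\text{the dominant element of }W(\mu)\circ(-\mu-2\rho),\qquad d_\mu=|\Delta_+|-|\Delta_+(\mu)|.
\end{equation}

\subsection{The Zhu algebra and the mode transition algebra}

Let $\A$ be the Zhu algebra of $L_k(\g)$, and put $\A_\la=U(\g)/\operatorname{Ann}L(\la)$. We regard a $U(\g)$-bimodule as a $\g\oplus\g$-module by $(a,b)\cdot x=ax-xb$. The mode transition algebra $\fA$ of \cite{DGK} is likewise a module over two copies of $\hat\g$, where $a(j)$ in the second copy acts by $x\mapsto-x\,a(-j)$. It is the largest quotient of the module induced from the bimodule $U(\g)$ that is an $L_k(\g)$-module for both copies. The same holds with $\A$ in place of $U(\g)$.

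\begin{theorem}\label{thm:known}
Let $k$ be admissible.
\begin{enumerate}
\item \cite[Main theorem]{A16} The highest-weight $\hat\g$-modules that are $L_k(\g)$-modules are exactly the simple modules $\hL(\la)$ with $\la\in\Prk$.
\item \cite[Theorem 5.3.1]{A15} The associated variety of $L_k(\g)$ lies in the nilpotent cone.
\item \cite[Theorem 3.4]{AvE} $\A=\prod\A_\la$, with one factor for each central character of a weight in $\Prk$.
\item \cite[Theorem B]{ALb} $L_k(\g)$ satisfies the strong identity condition. Thus \cite[Lemma 5.1.5]{DGK} there are elements $\I_d\in\fA$, with $\I_0=1$ and $\I_d=0$ for $d<0$, such that
\begin{equation}\label{eq:strong}
a(j)\,\I_d=\I_{d-j}\,a(j)\qquad(a\in\g,\ j,d\in\Z).
\end{equation}
\end{enumerate}
\end{theorem}

For dominant $\mu$, the annihilator of $L(\mu)$ is the unique maximal ideal with the central character of $\mu$. So $\Prk$ is the set of all dominant weights whose central character occurs in $\A$. The antipode of $U(\g)$ descends to $\A$, and therefore $\dagger$ is an involution of $\Prk$.

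\subsection{Harish-Chandra bimodules}

Let $\la$ be a dominant regular weight of a semisimple Lie algebra. Let $U_\chi$ be the quotient of the enveloping algebra by its central character, and let $M(\la)$ be the Verma module. We use two classical facts.

First, $X\mapsto X\otimes_{U_\chi}M(\la)$ is an equivalence from Harish-Chandra bimodules with right central character $\chi$ to the modules in category $\cO$ with weights in $\la+P$ \cite[Theorem 5.9]{BG}. It sends $\A_\la$ to $L(\la)$.

Second, $L(\la)$ has a BGG resolution by the modules $M(w\circ\la)$, $w\in W(\la)$ \cite{GJ}. If $\ell_\la$ is the length function of $W(\la)$, this gives
\begin{equation}\label{eq:kostant}
\ch L(\la)=\sum_{w\in W(\la)}(-1)^{\ell_\la(w)}\ch M(w\circ\la),\qquad
H^j(\n,L(\la))=\bigoplus_{\ell_\la(w)=j}\C_{w\circ\la}.
\end{equation}

The next lemma is the argument of \cite[Proposition 4.16]{ALb}, stated for all equivariant modules.

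\begin{lemma}\label{lem:proj}
Let $\mathfrak l$ be a reductive Lie algebra, let $\la$ be a dominant regular weight of $\mathfrak l$, and put $\A_\la=U(\mathfrak l)/\operatorname{Ann}L(\la)$. Let $H$ be a connected reductive group with derived Lie algebra $[\mathfrak l,\mathfrak l]$. Every right $\A_\la$-module with a compatible algebraic action of $H$ is projective over $\A_\la$.
\end{lemma}

\begin{proof}
We may assume that $\mathfrak l$ is semisimple and $H$ is simply connected. An equivariant module is a quotient of a direct sum of free modules $F\otimes\A_\la$, with $F$ a finite-dimensional representation. It suffices to show that these are semisimple as equivariant modules, that is, as Harish-Chandra bimodules. By the equivalence above, this means that $F\otimes L(\la)$ is semisimple.

By \eqref{eq:kostant}, the product of $\ch(F\otimes L(\la))$ with the Weyl denominator is a finite $W(\la)$-alternating sum. So $\ch(F\otimes L(\la))$ is a combination of the characters $\ch L(\mu)$ with $\mu\in\la+P$ dominant regular, and all composition factors have this form. Distinct such modules lie in distinct blocks, and simple modules have no self-extensions in $\cO$.
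\end{proof}

\section{Constant terms of coinvariants}

\subsection{Coinvariants on the stack of bundles}

\begin{setting}\label{setting}
Let $\cS$ be an affine scheme of finite type over $\C$, and let $C\to\cS$ be a family of proper nodal curves, possibly disconnected. Let $P_1,\dots,P_n$ be disjoint sections in the smooth locus, with formal coordinates $t_i$, that meet every component of every fiber. Put $D=\sum P_i$ and $C^\circ=C\setminus D$. Let $\cF$ be a $T$-bundle of degree zero on every component of every fiber, trivialized on the formal discs at the $P_i$.
\end{setting}

Let $\hB\to\cS$ classify $G$-bundles $\cP$ with trivializations on these discs. Equivalently, it classifies bundles on $C^\circ$ with trivializations on the punctured discs. The group $\prod_iG(\!(t_i)\!)$ acts on $\hB$. The quotient $\cB_m$ by the $m$-th congruence subgroup is an algebraic stack, smooth over $\cS$.

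Put $\hat\g_n=\bigoplus_i\g(\!(t_i)\!)\oplus\C K$. The loop algebra acts transitively along the fibers of $\hB$, with stabilizer $\g_\out=H^0(C^\circ,\ad\cP)$. Choose an $\omega_{C/\cS}$-valued connection on $\cP|_{C^\circ}$, equal to $d+\theta_i$ at $P_i$. By the residue theorem,
\begin{equation}\label{eq:split}
X\longmapsto X-\sum_i\Res_{P_i}(\theta_i,X)\,K
\end{equation}
lifts $\g_\out$ to $\hat\g_n$. The lift is unique because $\g_\out$ is perfect.

All $\hat\g_n$-modules $M$ below are smooth, of level $k$, and integrable for some congruence subgroup. The \emph{sheaf of coinvariants} is
\[
\VV(M)=\VV_C(M)=(\cO_{\hB}\otimes M)/\g_\out(\cO_{\hB}\otimes M).
\]
Its formation commutes with base change. For large $m$ it descends to $\cB_m$, and the diagonal action of $\hat\g_n$ makes it a module over a sheaf $\DD$ of twisted differential operators relative to $\cS$ \cite[Chapters 17 and 18]{FBZ}. On a smooth curve, its fiber at the trivial bundle is the space of VOA coinvariants \cite[Section 9.3]{FBZ}.

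\begin{remark}\label{rem:linear}
We will often mark additional points. Since $C^\circ$ is affine, $\g_\out$ surjects onto jets of any order at those points. Hence $\hat\g_n$ alone acts transitively on each finite-level stack with the additional points, and it determines the $\DD$-module structure. An $\cO$-linear map that commutes with $\hat\g_n$ is therefore a map of twisted $D$-modules.
\end{remark}

From now on, $M$ is a tensor product of $L_k(\g)$-modules placed at $P_1,\dots,P_n$.

\begin{lemma}\label{lem:null}
\begin{enumerate}
\item Let $M'$ be a module at additional points, and let $\overline{M'}$ be its largest quotient that is an $L_k(\g)$-module at each of them. Then $\VV(M\otimes M')=\VV(M\otimes\overline{M'})$.
\item $\VV(M\otimes L_k(\g))$ is the pullback of $\VV(M)$.
\item Suppose that $C$ is obtained from $\widetilde C$ by gluing two additional points $Q_\pm$. Then $w\mapsto w\otimes1$ identifies the pullback of $\VV_C(M)$ with $\VV_{\widetilde C}(M\otimes\fA)$.
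\end{enumerate}
\end{lemma}

\begin{proof}
Since $C^\circ$ is affine, Shapiro's lemma gives (2) with $V^k(\g)$ in place of $L_k(\g)$. It also gives (3) with $\fA$ replaced by the module induced from the trivial representation of $\g\otimes\C[[x,y]]/(xy)$. This is the module induced from the bimodule $U(\g)$. So (2) and (3) follow from (1).

For (1), fix $w\in M\otimes M'$ and insert $v\in V^k(\g)$ at a variable smooth unmarked point. By the first paragraph, we obtain a linear map from the $\cP$-twisted vertex algebra bundle to $\VV(M\otimes M')$-valued functions of that point. Its expansion at any marked point is the class of $Y(v,t)w$, with the vertex operator acting at that point \cite[Sections 9.3, 9.5 and 10.3]{FBZ}.

The maximal ideal $I\subset V^k(\g)$ is stable under changes of coordinate and of trivialization, so it defines a subbundle. On this subbundle the expansions at the $P_i$ vanish. The $P_i$ meet every component of every fiber, so the map vanishes on the subbundle. Its expansions at the additional points then vanish too. Finally, the coefficients of $Y(v,t)w$ at those points, for $v\in I$, span the kernel of $M\otimes M'\to M\otimes\overline{M'}$.
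\end{proof}

\subsection{The constant term}

Let $\hN$ classify $TN$-bundles trivialized on the discs, together with an isomorphism of the induced $T$-bundle with $\cF$ that respects the trivializations. Let $\cN_m$ be its quotient at level $m\geq1$, and let $i\colon\cN_m\to\cB_m$ be extension of structure group. The bundle $\cF$ itself defines a section of $\cN_m$ and of $\cB_m$, denoted by $e$.

For a point of $\cN_m$, the bundle $\ad\cP(-mD)$ is filtered by line bundles of negative degree on every component. Therefore $i$ is unramified and lands in the Deligne--Mumford locus of $\cB_m$. Filtering $N$ by root subgroups exhibits $\cN_m$ as a tower of affine bundles over $\cS$.

The torus $T$ acts on $\cB_m$ by changing all the trivializations at once, and on $\cN_m$ by conjugation. The map $i$ is equivariant. Since $\cS$ is affine, the tower splits equivariantly:
\begin{equation}\label{eq:affine}
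\cN_m\cong\text{total space of }H^1(C,\n_\cF(-mD)).
\end{equation}

The Lie algebra $\bigoplus_i\n(\!(t_i)\!)\subset\hat\g_n$ acts transitively along the fibers of $\hN$, with stabilizer $\n_\out=H^0(C^\circ,\n_\cP)$. Using a $TN$-connection in \eqref{eq:split}, we see that the lift has no central term on $\n_\out$. This trivializes the twisting along $\cN_m$. Thus $Li^*\VV(M)$ is a complex of untwisted relative $D$-modules.

\begin{definition}
The \emph{constant term} of $M$ is the complex of $\cO(\cS)$-modules
\[
\EE(M)=\EE_C(M)=R\Gamma\big(\cN_m,\ \Omega^\bullet_{\cN_m/\cS}\otimes Li^*\VV(M)\big),
\]
with $\Omega^j$ in degree $j$. Restriction to $e$ defines a map $\ev\colon H^0\EE(M)\to e^*\VV(M)$.
\end{definition}

By the Poincar\'e lemma, de Rham cohomology does not change under pullback to a bundle of affine spaces. So $\EE(M)$ is independent of $m$ and may be computed on $\hN$. In particular, suppose that an isomorphism of pairs $(\hB,\hN)$ is equivariant for an automorphism $\phi$ of $\hat\g_n$ that preserves $\bigoplus_i\n(\!(t_i)\!)$. Then it identifies the constant term of $M$ with that of its twist ${}^\phi M$.

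In parts (2) and (3) of Lemma \ref{lem:null}, the maps between the spaces $\hN$ are torsors under pro-unipotent groups. Hence
\begin{equation}\label{eq:prop}
\EE(M\otimes L_k(\g))\cong\EE(M),\qquad \EE_C(M)\cong\EE_{\widetilde C}(M\otimes\fA).
\end{equation}
On a disjoint union of curves, $\EE$ satisfies the K\"unneth formula.

\subsection{Coherence}

In this subsection $M=\bigotimes_i\hL(\la_i)$ with $\la_i\in\Prk$. We may take $m=1$, and we omit it from the notation. A relative cotangent vector to $\cB$ is a Higgs field $\varphi\in H^0(C,\ad\cP\otimes\omega_C(D))$.

\begin{lemma}\label{lem:nilp}
The $\DD$-module $\VV(M)$ is coherent, and its characteristic variety consists of nilpotent Higgs fields.
\end{lemma}

\begin{proof}
The class of the highest-weight vector generates $\VV(M)$. The resulting good filtration is the image of the PBW filtration of $M$. So if $\varphi$ lies in the characteristic variety, its expansions at the $P_i$ lie in the support of $\gr M$.

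Let $f$ be a homogeneous invariant polynomial of positive degree. By Theorem \ref{thm:known}(2), some power $f^a$, of degree $b$ say, vanishes in $L_k(\g)/C_2(L_k(\g))$. Vectors of conformal weight $b$ in $C_2(V^k(\g))$ have PBW degree less than $b$. Hence the maximal ideal of $V^k(\g)$ contains a vector with PBW symbol $f^a$. The symbols of its modes are the coefficients of $f(\varphi(t))^a$, and they annihilate $\gr M$. Thus $f(\varphi)$ vanishes near each $P_i$, and so on every component.
\end{proof}

\begin{proposition}\label{prop:coh}
The complex $\EE(M)$ is bounded and has coherent cohomology. It is zero unless $\sum_i\la_i\in P$.
\end{proposition}

\begin{proof}
Put $\la=\sum_i\la_i$. Let $T$ act on $M$ by its weights shifted by $-\la$. Then $T$ acts on $\VV(M)$, preserves its good filtration, and acts algebraically on the cohomology of $\EE(M)$. Consider the right $\DD$-module $\mathcal K=\omega_{\cN/\cS}\otimes_{D_{\cN/\cS}}i^*\DD$. Up to a shift,
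\[
\EE(M)=R\Gamma\big(\cN,\mathcal K\otimes^L_{\DD}\VV(M)\big).
\]

\emph{Only one weight occurs.} An element $h\in\h$, placed diagonally in $\hat\g_n$, defines a section of $\DD$. The derivative of the $T$-action is $[h,\cdot\,]$ on $\DD$, and it is $h-\la(h)$ on $\VV(M)$.

Along $\cN$, the operator $h$ is the vector field of the $T$-action plus a function. This function is $T$-invariant, so by \eqref{eq:affine} it is determined by its value on $e$. There $h$ belongs to $\g_\out$, and its central term in \eqref{eq:split} is zero because $\cF$ has degree zero. So the function vanishes, and the derivative of the $T$-action on $\mathcal K$ is right multiplication by $-h$.

Inner derivations act trivially on $\Tor$. Hence $\h$ acts on the cohomology of $\EE(M)$ by $-\la$. This is impossible for $\la\notin P$ unless the cohomology is zero.

\emph{Every weight space is coherent.} Let $O$ be the ring of functions on the conormal bundle $T^*_\cN\cB$. Then $\gr\mathcal K$ is an invertible $O$-module. The conormal bundle is locally regularly embedded in $T^*(\cB/\cS)$, so
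\[
\mathcal T=\bigoplus_j\Tor_j^{\gr\DD}\big(\gr\mathcal K,\gr\VV(M)\big)
\]
is a finitely generated $T$-equivariant $O$-module.

The normal bundle of $\cN$ along $e$ is $H^1(C,(\g/\n)_\cF(-D))$. Together with \eqref{eq:affine}, this shows that $O$ is generated over its weight-zero part $O_0$ by finitely many elements whose weights are negative roots. Thus each weight space of $\mathcal T$ is finitely generated over $O_0$.

Moreover, $\Spec O_0$ is the $T$-fixed locus $\h\otimes H^0(C,\omega_C(D))$. The annihilator of $\mathcal T$ is $T$-stable, so its weight-zero part cuts out the intersection of this locus with the support of $\mathcal T$. By Lemma \ref{lem:nilp}, that intersection lies in the zero section $\cS$. So each weight space of $\mathcal T$ is finitely generated over $\cO(\cS)$.

To finish, replace $\DD$, $\mathcal K$ and $\VV(M)$ by their Rees versions, with parameter $\hbar$. Let $E$ be one weight space of the total cohomology of the resulting complex. It is a graded $\cO(\cS)[\hbar]$-module that is bounded below, and $E/\hbar E$ embeds in a weight space of $\mathcal T$. By the graded Nakayama lemma, $E$ is finitely generated. The corresponding weight space of $H^*\EE(M)$ is $E/(\hbar-1)E$.
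\end{proof}

\section{Factorization}

\subsection{Averaging}

Let $\Pi$ be a parahoric subgroup of the product of the loop groups at some additional points, with Levi subgroup $H$ containing the torus $T$ at each point. Put $\mathfrak l=\operatorname{Lie}H\oplus\C K$. For an $\mathfrak l$-module $X$ of level $k$, let $\Ind X$ be the module induced from $\operatorname{Lie}\Pi\oplus\C K$. Let $U$ be a closed subgroup of $H$ contained in the product of the groups $N(\!(t)\!)$, and let $\mathfrak u$ be its Lie algebra.

Put $\Av X=\Omega^\bullet(U)\otimes X$, with differential $d-du\,u^{-1}$. An element $a\in\mathfrak l$ acts at the point $u\in U$ by $\Ad_u(a)$, and this action commutes with the differential. The complex $\Av X$ computes the derived functor of $\mathfrak u$-locally nilpotent vectors. In particular, $\mathfrak u$ acts locally nilpotently on its cohomology, and evaluation at $1\in U$ is a map $\Av X\to X$ that induces an isomorphism on $\mathfrak u$-cohomology. If $\mathfrak u$ is spanned by one root vector $x$, the cohomology of $\Av X$ is that of $X\to X[x^{-1}]$.

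\begin{proposition}\label{prop:av}
Let $\la$ be a dominant regular weight of $\mathfrak l$ of level $k$, and let $X$ be an $\A_\la$-module. If $\Av X$ has a single nonzero cohomology module $X'$, in degree $d$, then
\[
\EE(M\otimes\Ind X)\cong\EE(M\otimes\Ind X')[-d].
\]
\end{proposition}

\begin{proof}
We first show that the functor $\Psi(X)=\VV(M\otimes\Ind X)$ is exact on $\A_\la$-modules. We have $\Psi(X)=\Psi(\A_\la)\otimes_{\A_\la}X$. Take the pro-unipotent radical of $\Pi$ as the level at the additional points. The resulting stack is an $H$-torsor over the stack with level $\Pi$. The sheaf $\Psi(\A_\la)$ is $H$-equivariant, since $H$ acts on $\Ind\A_\la$ by conjugation. Its sections over the preimage of any smooth affine chart therefore form an equivariant right $\A_\la$-module. This module is flat by Lemma \ref{lem:proj}, so $\Psi$ is exact.

The complex $\Av X$ consists of $\A_\la$-modules. By exactness, $\Psi(\Av X)$ is quasi-isomorphic to $\Psi(X')[-d]$.

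Now let $a\colon U\times\hB\to\hB$ be the action. The stabilizer of $u\cP$ is the conjugate by $u$ of the stabilizer of $\cP$. Also $\Av$ commutes with $\Ind$, because $U\subset\Pi$. Hence $\Psi(\Av X)$ is the de Rham complex along $U$ of $a^*\Psi(X)$. The group $U$ preserves $\hN$ and the trivialization of the twisting. So the constant term of $\Psi(\Av X)$ is the de Rham cohomology of $a^*Li^*\Psi(X)$ on $U\times\hN$. By the Poincar\'e lemma for $a\colon U\times\hN\to\hN$, this is $\EE(M\otimes\Ind X)$.
\end{proof}

\subsection{Local cohomology of the Zhu algebra}

\begin{proposition}\label{prop:local}
Let $\la\in\Prk$, and average the $\g\oplus\g$-module $\A_\la$ over $U=1\times N$. Then $\Av\A_\la$ has cohomology only in degree $d_\la$, where it equals
\[
\bigoplus_{\mu\in\Prk\cap\,W\circ\la}L(\mu)\boxtimes L(\mu^\dagger).
\]
\end{proposition}

\begin{proof}
Put $\Lambda=\Prk\cap W\circ\la$. In this proof, $\n$ and $\h$ act through the second copy of $\g$. That copy acts through $\A_{\la^\dagger}$, whose simple highest-weight modules are the $L(\mu^\dagger)$ with $\mu\in\Lambda$.

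We claim that every $\A_{\la^\dagger}$-module on which $\n$ acts locally nilpotently is a direct sum of these. A finitely generated one has finite length and is $\h$-locally finite, because it has a central character. The weights $\mu^\dagger$ are distinct modulo the root lattice, so we may assume that all composition factors are the same $L(\mu^\dagger)$. The top generalized weight space then generates the module and is killed by $\n$. Since the central character is regular, $\h$ acts semisimply on $\n$-invariants. So the module is a sum of highest-weight modules, each of which is simple. This proves the claim.

Thus $H^b(\Av\A_\la)=\bigoplus_{\mu\in\Lambda}X^b_\mu\boxtimes L(\mu^\dagger)$ for some $\g$-modules $X^b_\mu$. Consider the spectral sequence
\[
H^a\big(\n,H^b(\Av\A_\la)\big)\Longrightarrow H^{a+b}(\n,\A_\la)
\]
in the weight $-\mu-2\rho$. By \eqref{eq:kostant}, this weight occurs only in the cohomology of $L(\mu^\dagger)$, once, and in degree $|\Delta_+(\mu)|$. Hence
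\begin{equation}\label{eq:mult}
X^b_\mu=H^{b+|\Delta_+(\mu)|}(\n,\A_\la)_{-\mu-2\rho}=H_{d_\mu-b}(\n,\A_\la)_{-\mu},
\end{equation}
where the second equality is Poincar\'e duality for $\n$.

Both $U(\g)$ and $U(\g)/U(\g)\n$ are free over the center, and the central character is regular. So $U_\chi\otimes^L_{U(\n)}\C=\bigoplus_{w\in W}M(w\circ\la)$, and
\[
H_j(\n,\A_\la)_{-\mu}=\Tor_j^{U_\chi}(\A_\la,M(\mu)).
\]
Resolve $\A_\la$ by Harish-Chandra bimodules of the form $F\otimes U_\chi$. These are free as right modules. Since $\mu$ is dominant regular, tensoring with $M(\mu)$ is exact on Harish-Chandra bimodules. So the group above is $L(\mu)$ for $j=0$ and zero otherwise. Now \eqref{eq:mult} gives the result, as $d_\mu=d_\la$.
\end{proof}

\begin{theorem}[Factorization theorem]\label{thm:fact}
Assume Setting \ref{setting}, with $C$ obtained from $\widetilde C$ by gluing two points $Q_\pm$. Then
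\[
\EE_C(M)\cong\bigoplus_{\mu\in\Prk}\EE_{\widetilde C}\big(M\otimes\hL(\mu)\otimes\hL(\mu^\dagger)\big)[-d_\mu].
\]
The block $\A_\la$ of $\A$ contributes the summands with $\mu\in W\circ\la$.
\end{theorem}

\begin{proof}
By \eqref{eq:prop}, Lemma \ref{lem:null}(1) and Theorem \ref{thm:known}(3), the left side is the sum over the blocks of $\EE_{\widetilde C}(M\otimes\Ind\A_\la)$. Apply Proposition \ref{prop:av} with $H=G\times G$, the weight $(\la,\la^\dagger)$ and $U=1\times N$. By Proposition \ref{prop:local}, this replaces $\A_\la$ by the sum of the modules $L(\mu)\boxtimes L(\mu^\dagger)$, shifted by $-d_\la$. Finally, Lemma \ref{lem:null}(1) and Theorem \ref{thm:known}(1) replace the induced modules by their simple quotients.
\end{proof}

\section{Smoothing in every genus}

In this section $M=\bigotimes_i\hL(\la_i)$ with $\la_i\in\Prk$.

\subsection{Smoothing over an Artinian base}

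\begin{theorem}[Smoothing theorem]\label{thm:smooth}
Assume Setting \ref{setting} with $\cS=\Spec R$, where $(R,\mathfrak m)$ is an Artinian local ring. Suppose that the closed fiber $C_0$ has $\delta$ nodes and normalization $\widetilde C$. Then $\VV_C(M)$ is flat over $R$, and
\[
\EE_C(M)\cong\EE_{\widetilde C}(M\otimes\fA^{\otimes\delta})\otimes R\cong\EE_{C_0}(M)\otimes R.
\]
There are corresponding isomorphisms for $e^*\VV$, and they commute with $\ev$.
\end{theorem}

\begin{proof}
\emph{Reduction to a sewn family.} At each node, choose coordinates $x,y$ on the two branches and a formal trivialization of $\cF|_{C_0}$. Sewing $\widetilde C$ by the equations $xy=\varepsilon$, with one parameter for each node, gives a versal deformation of the affine curve $C_0^\circ$. So $C^\circ\cong C'^\circ$ for a family $C'$ sewn with parameters in $\mathfrak m$. Line bundles on an affine scheme deform uniquely, so this isomorphism also identifies $\cF$ with the sewn $T$-bundle.

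The two identifications on the punctured disc at $P_i$ differ by $\exp(\xi_i)$, where
\[
\xi_i\in\mathfrak m\otimes\big(\C(\!(t_i)\!)\partial_{t_i}\ltimes\h(\!(t_i)\!)\big).
\]
This gives an isomorphism between the pairs $(\hB,\hN)$ of $C$ and $C'$ that preserves $e$. By the Sugawara construction, $\exp(\xi_i)$ acts on $M\otimes R$ and identifies this module with its twist. We may therefore assume that $C=C'$. To lighten the notation we treat one node. For several nodes one takes the tensor product of the elements $\I$ below.

\emph{The smoothing morphism.} A bundle on $\widetilde C$ that is trivialized at $Q_\pm$ can be glued to the trivial bundle on $\Spec R[[x,y]]/(xy-\varepsilon)$. This defines a map
\[
\sigma\colon\hB_{\widetilde C}\times\cS\longrightarrow\hB_C
\]
that commutes with the loop groups at the $P_i$ and respects $\hN$ and $e$. It factors through a finite level at $Q_\pm$, because $\varepsilon$ is nilpotent. Modulo $\mathfrak m$ it is a torsor under $G(\C[[x,y]]/(xy))$. Its source and target are flat over $R$, so it is faithfully flat.

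Put $\I=\sum_d\varepsilon^d\I_d\in\fA\otimes R$. An element $a\otimes x^ry^s$ acts on $\fA\otimes R$ as $\varepsilon^sa(r-s)$ at $Q_+$ plus $\varepsilon^ra(s-r)$ at $Q_-$. It kills $\I$ by \eqref{eq:strong}.

The cocycle of the two copies of $\hat\g$ vanishes on $\g\otimes R[[x,y]]/(xy-\varepsilon)$. Since the lift \eqref{eq:split} is unique, the lifts for $C$ and for $\widetilde C$ agree on the algebra $\g_\out$ of $C$. Therefore $w\mapsto w\otimes\I$ defines a map
\begin{equation}\label{eq:alpha}
\sigma^*\VV_C(M)\longrightarrow\VV_{\widetilde C}(M\otimes\fA)\otimes R.
\end{equation}
It is a map of twisted $D$-modules by Remark \ref{rem:linear}. Modulo $\mathfrak m$ it is the isomorphism of Lemma \ref{lem:null}(3). As $\mathfrak m$ is nilpotent and the target is flat over $R$, the map \eqref{eq:alpha} is an isomorphism. By faithful flatness, $\VV_C(M)$ is flat over $R$.

\emph{Constant terms.} Pullback along $\sigma$, followed by \eqref{eq:alpha}, gives a map
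\[
\EE_C(M)\longrightarrow\EE_{\widetilde C}(M\otimes\fA)\otimes R
\]
that commutes with $\ev$. By flatness, its derived reduction modulo $\mathfrak m$ is the quasi-isomorphism \eqref{eq:prop}. Hence it is a quasi-isomorphism.
\end{proof}

\subsection{Local freeness and the connection}

\begin{theorem}\label{thm:free}
Assume Setting \ref{setting} with $\cS$ smooth. The cohomology sheaves of $\EE_C(M)$ are locally free of finite rank. Their formation commutes with base change to any smooth scheme, and in particular to closed points.
\end{theorem}

\begin{proof}
Fix a closed point $s$ and put $R_r=\cO_{\cS,s}/\mathfrak m_s^r$. Locally, $\VV=\VV_C(M)$ is a finitely generated module over the Noetherian ring $\DD$, in which $\cO_\cS$ is central. By the Artin--Rees lemma, the map $\Tor_1^{\cO_\cS}(\VV,R_r)\to\Tor_1^{\cO_\cS}(\VV,\C)$ is zero for large $r$. Its cokernel is $\Tor_1^{R_r}(\VV\otimes R_r,\C)$, which vanishes by Theorem \ref{thm:smooth}.

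So $\Tor_1^{\cO_\cS}(\VV,R_r)=0$ for all $r$. The first syzygy of $\VV$ over $\DD$ then has flat reductions to every $R_r$ as well. Repeating the argument shows that all higher $\Tor$ groups vanish. Consequently
\[
\EE_C(M)\otimes^LR_r=\EE_{C\otimes R_r}(M)\cong\EE_{C_s}(M)\otimes R_r.
\]

By Proposition \ref{prop:coh}, we can represent $\EE_C(M)$ at $s$ by a minimal bounded complex of finite free $\cO_{\cS,s}$-modules. By the last display, the total length of its cohomology modulo $\mathfrak m_s^r$ equals the total length of its terms. So its differential vanishes modulo every $\mathfrak m_s^r$, and is zero. This proves local freeness and base change to $s$. Base change to a smooth scheme can then be checked on fibers.
\end{proof}

We now pass to moduli, as in \cite{TUY}. Locally on the base, any family of stable curves can be put in Setting \ref{setting} by adding points that carry the vacuum and choosing coordinates. By \eqref{eq:prop}, the result is canonically independent of the added points. Changes of coordinate act on $\hL(\la)$ through the operators $L(j)$, $j>0$, and the integer grading. So for trivial $\cF$ the cohomology sheaves descend to a graded vector bundle $\EE_{g,n}(\la_\bullet)$ on $\Mb_{g,n}$. The isomorphisms of Theorem \ref{thm:fact} commute with changes of coordinate and descend as well. On ordinary modules the group $T[[t]]$ also acts, and in that case we obtain a graded vector bundle on $\mathcal J_{g,n}$.

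\begin{proposition}\label{prop:conn}
The bundle $\EE_{g,n}(\la_\bullet)$ has a projectively flat connection with logarithmic poles along the boundary. It is induced by the Virasoro algebras at the marked points, whose action commutes with propagation of vacua and with factorization.
\end{proposition}

\begin{proof}
The Virasoro algebras at the $P_i$ act on the stack of coordinatized curves by regluing the discs, and they generate its logarithmic tangent sheaf \cite{TUY}. They act compatibly on $\hB$, $\hN$ and $M$, hence on $\EE(M)$. The isomorphisms in \eqref{eq:prop} and Theorem \ref{thm:fact} are constructed at other points, so they commute with this action.

It remains to show that the stabilizer $\operatorname{Vect}(C^\circ)$ acts by scalars. By local freeness, we may assume that $C$ is smooth. Over smooth curves, $\VV(M)$ is a twisted $D$-module on the total space of $\hB$. More precisely, the central extension of $\big(\C(\!(t)\!)\partial_t\ltimes\g(\!(t)\!)\big)^n$ that acts on $M$ splits over the stabilizer of $(C,\cP)$, and the split subalgebra kills the coinvariants \cite{BF}.

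For $\cP\in\hN$, intersect this stabilizer with $\big(\C(\!(t)\!)\partial_t\ltimes\n(\!(t)\!)\big)^n$. The result is an extension of $\operatorname{Vect}(C^\circ)$ by $\n_\out$. The splitting has no central term on $\n_\out$, so it comes from the unique splitting over the perfect Lie algebra $\operatorname{Vect}(C^\circ)$. Thus the twisting on the total space of $\hN$ is pulled back from the moduli of curves. The Virasoro action on $\EE(M)$ is the resulting twisted Gauss--Manin connection.
\end{proof}

\section{Fusion rules and rank}

Unless stated otherwise, $\cS$ is now a point and $\cF$ is trivial.

\subsection{Genus zero with ordinary modules}

\begin{lemma}\label{lem:low}
Let $M$ be a tensor product of simple ordinary modules. In each of the following cases, $\EE(M)$ lies in degree zero and $\ev$ is an isomorphism:
\begin{enumerate}
\item $C\to\cS$ is a family of curves of genus zero and $\cF$ is trivial;
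\item $C$ is a smooth curve of genus one, and the line bundle $\cF^\alpha$ is nontrivial for every root $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M$ is ordinary, $\VV(M)$ is pulled back from the stack of unframed bundles.

In case (1), the trivial bundle has no deformations. Its preimage in $\cB_1$ is the open substack $(G^n/G)\times\cS$, which contains $\cN_1=(N^n/N)\times\cS$. There $\VV(M)=\cO\boxtimes e^*\VV(M)$ with the trivial connection, and the claim follows.

In case (2), the cotangent space at $\cF$ of the stack of unframed bundles is $\h\otimes H^0(C,\omega_C)$. It contains no nonzero nilpotent element. By Lemma \ref{lem:nilp}, $\VV(M)$ is $\cO$-coherent near $\cF$, hence locally free there. Since $H^1(C,\n_\cF)=0$, the space $\cN_1$ is the $N^n$-orbit of $e$. So $Li^*\VV(M)$ is again the trivial connection with fiber $e^*\VV(M)$.
\end{proof}

In particular, the three-point constant terms of ordinary modules give their fusion rules $N_{\nu\nu'}^{\nu''}$; see \cite[Section 6]{ALa}.

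\subsection{Spectral flow}

For $w\in\overline W$, let ${}^w\hL(\la)$ be the twist of $\hL(\la)$ whose weights are moved by $w$. It is again an $L_k(\g)$-module.

\begin{lemma}\label{lem:twist}
Let $\nu\in\PrZ$ and $w\in\overline W$. Let $y\in w\widehat W_k$ be the element for which $y\circ\hat\nu$ is dominant. There is an integer $j\equiv\ell(y)\pmod2$, independent of the curve and of $M$, such that
\[
\EE\big(M\otimes{}^w\hL(\nu)\big)\cong\EE\big(M\otimes\hL(w*\nu)\big)[-j].
\]
\end{lemma}

\begin{proof}
Let $\la\in\Prk$ and $u\in\overline W$, and let $s$ be the reflection in an affine simple root $\alpha$. We compare ${}^u\hL(\la)$ with ${}^{us}\hL(s*\la)$.

Suppose that $\alpha$ is integral for $\hat\la$. Then $s*\la=\la$, and $\hL(\la)$ is integrable for the corresponding $\mathfrak{sl}_2$. So the two modules are isomorphic.

Suppose that $\alpha$ is not integral. Then $s*\la$ is the finite part of $s\circ\hat\la$. Put $\gamma=u\alpha$, and let $\Pi$ be the $u$-conjugate of the minimal parahoric of $\alpha$. Let $X_+$ and $X_-$ be the simple modules over its Levi subalgebra with weights $u\hat\la-\Z_{\geq0}\gamma$ and $u\hat\la+\Z_{>0}\gamma$. They have the same annihilator. The weight $u\hat\la$ is dominant regular for this Levi subalgebra because it is not integral. By Theorem \ref{thm:known}(1), our two modules are the largest $L_k(\g)$-quotients of $\Ind X_+$ and $\Ind X_-$.

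Exactly one of $\pm\gamma$ is a root of $\n(\!(t)\!)$. Let $U$ be its root subgroup and $x$ its root vector. If that root is $\gamma$, then $x$ acts freely on $X_-$ and $X_-[x^{-1}]/X_-=X_+$. If it is $-\gamma$, the roles of $X_\pm$ are exchanged. By Proposition \ref{prop:av} and Lemma \ref{lem:null}(1), the two constant terms agree up to a shift by $\pm1$.

Write $w=\pi s_1\cdots s_r$ with $\ell(\pi)=0$. Apply the comparison $r$ times, starting from the right, and use ${}^\pi\hL(\la)=\hL(\pi*\la)$. This gives the isomorphism. Deleting the integral steps from the word leaves an element of $w\widehat W_k$ that takes $\hat\nu$ to a dominant weight, namely $y$. So the number of non-integral steps has the parity of $\ell(y)$.
\end{proof}

\begin{lemma}\label{lem:flow}
On $\mathbb P^1$, the complex $\EE\big(\bigotimes_i{}^{t_{\beta_i}}\hL(\nu_i)\big)$, with $\nu_i\in\PrZ$, depends on the $\beta_i\in\check P$ only through their sum.
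\end{lemma}

\begin{proof}
Place the marked points at $z_i\in\C$, and let $\gamma_i\in\check P$ have sum zero. Then $f=\prod_i(z-z_i)^{\gamma_i}$ is a map from $C^\circ$ to the adjoint torus. Conjugation by $f$ is an automorphism of $G$ and of $N$ over $C^\circ$, hence an automorphism of the pair $(\hB,\hN)$. At $P_i$, the map $f$ is $t_i^{\gamma_i}$ times a regular loop. Twisting by a regular loop does not change an ordinary module. So twisting the $i$-th module by $t_{\gamma_i}$, for all $i$ at once, does not change $\EE$.
\end{proof}

\subsection{The rank formula}

Let $\mathsf F$ be the free $\Z[v^{\pm1}]$-module with basis $[\la]$, $\la\in\Prk$. Define symmetric multilinear forms on it by
\[
\langle\la_1,\dots,\la_n\rangle_g=\sum_jv^j\rk\EE^j_{g,n}(\la_\bullet),
\]
adding vacua in the unstable range. For $\beta\in\check P$ and $\nu\in\PrZ$, put $[\beta,\nu]=v^j[t_\beta*\nu]$, with $j$ as in Lemma \ref{lem:twist}. Inserting $[\beta,\nu]$ computes the constant term with the module ${}^{t_\beta}\hL(\nu)$. By \eqref{eq:param}, every $[\la]$ is of this form up to a power of $v$.

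\begin{theorem}[Rank formula]\label{thm:rank}
Let $\la_i=t_{\beta_i}*\nu_i$ with $\beta_i\in\check P$ and $\nu_i\in\PrZ$. Put $\beta=\sum_i\beta_i$ and $\nu_0=t_\beta*0$. Then $\EE_{g,n}(\la_\bullet)=0$ unless $\nu_0$ is ordinary. If $\nu_0$ is ordinary, then $\EE_{g,n}(\la_\bullet)$ lies in a single degree and
\[
\rk\EE_{g,n}(\la_\bullet)=|\Gamma|^g\,N_g(\nu_0,\nu_1,\dots,\nu_n).
\]
If all the $\la_i$ are ordinary, that degree is zero.
\end{theorem}

\begin{proof}
Choose $\Sigma$ as in \eqref{eq:param}, with $0\in\Sigma$. Suppose that $\gamma+\gamma'+\gamma''\in\Sigma$. By Lemma \ref{lem:flow} we can move all the spectral flow to the third point. Proposition \ref{prop:coh} and Lemma \ref{lem:low} then give
\begin{equation}\label{eq:three}
\big\langle[\gamma,\nu],[\gamma',\nu'],[\gamma'',(\nu'')^\dagger]\big\rangle_0=\delta_{\gamma+\gamma'+\gamma'',0}\,N_{\nu\nu'}^{\nu''}.
\end{equation}
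The same argument with two points shows that $\{[\gamma,\nu]\}$ and $\{[-\gamma,\nu^\dagger]\}$, for $\gamma\in\Sigma$ and $\nu\in\PrZ$, are dual bases for the two-point form $\eta$. In particular, $\eta$ is invertible.

Let $c=\sum_\mu v^{d_\mu}[\mu]\otimes[\mu^\dagger]$. By Theorems \ref{thm:fact} and \ref{thm:free}, cutting a curve at a node inserts $c$. Applied to $\langle\la,0,0,\mu\rangle_0$, this gives $\eta=\eta c\eta$, so $c=\eta^{-1}$. The forms $\langle\,\cdots\rangle_g$ are therefore the correlators of a commutative Frobenius algebra structure on $\mathsf F$, with unit $[0]$. By \eqref{eq:three}, its product is
\begin{equation}\label{eq:product}
[\gamma,\nu]\,[\gamma',\nu']=\sum_{\nu''}N_{\nu\nu'}^{\nu''}\,[\gamma+\gamma',\nu''].
\end{equation}

Its handle element is $\sum_{\gamma\in\Sigma}\sum_\nu[\gamma,\nu][-\gamma,\nu^\dagger]=|\Gamma|\sum_\nu[\nu][\nu^\dagger]$. Hence
\[
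\big\langle[\beta_1,\nu_1],\dots,[\beta_n,\nu_n]\big\rangle_g=|\Gamma|^g\,\eta\Big([\beta,0],\ [\nu_1]\cdots[\nu_n]\big(\textstyle\sum_\nu[\nu][\nu^\dagger]\big)^g\Big).
\]
The first argument of $\eta$ is a power of $v$ times $[\nu_0]$. The second is an integer combination of ordinary classes. So the right side vanishes unless $\nu_0$ is ordinary, and then it is a power of $v$ times the stated rank. For ordinary weights, take all $\beta_i=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\subsection{The Verlinde formula}

In this subsection $\g$ is simply laced, with root lattice $\Z\Delta$. Then $\widehat W_k=W\ltimes q\Z\Delta$ and $|\Gamma|=q^{\rk\g}$. Write admissible weights as $\hat\la=t_\beta\bar y\circ\hat\nu$ and $\hat\mu=t_{\beta'}\bar y'\circ\hat\nu'$, with $\bar y,\bar y'\in W$ and $\nu,\nu'\in\PrZ$. The matrix of \cite[Theorem 3.6]{KW} is
\[
S_{\la\mu}=\frac{\mathrm i^{|\Delta_+|}\det(\bar y\bar y')}{|P/pq\Z\Delta|^{1/2}}\;e^{-2\pi\mathrm i\left((\nu+\rho,\beta')+(\nu'+\rho,\beta)+\kappa(\beta,\beta')\right)}\sum_{w\in W}\det(w)\,e^{-2\pi\mathrm i(w(\nu+\rho),\nu'+\rho)/\kappa}.
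\]
It is unitary, and the entries $S_{0\mu}$ are real and nonzero.

\begin{theorem}\label{thm:verlinde}
For simply-laced $\g$, formula \eqref{eq:verlinde} holds for all $g$ and all $\la_1,\dots,\la_n\in\Prk$.
\end{theorem}

\begin{proof}
Put $x_\la(\mu)=S_{\la\mu}/S_{0\mu}$ and $\tau_\mu=\exp(-2\pi\mathrm i(\mu+\rho)/\kappa)\in T$. We have $\mu+\rho=\bar y'(\nu'+\rho)+\kappa\beta'$ and $(-1)^{\ell(t_\beta)}=e^{2\pi\mathrm i(\beta,\rho)}$. So the Weyl character formula gives
\begin{equation}\label{eq:ratio}
x_\la(\mu)=(-1)^{\ell(t_\beta\bar y)}\,e^{-2\pi\mathrm i(\beta,\mu)}\,\ch L(\nu)(\tau_\mu).
\end{equation}

Specialize $\mathsf F$ at $v=-1$ and extend scalars to $\C$. Then $[\la]\mapsto x_\la$ is a linear isomorphism onto the functions on $\Prk$. Since $\mu\in P+\kappa P$, the factor $e^{-2\pi\mathrm i(\beta,\mu)}$ depends only on $\beta$ modulo $q\Z\Delta$. The sign in \eqref{eq:ratio} is the sign $(-1)^j$ of Lemma \ref{lem:twist}. Therefore, for every $\beta\in\check P$,
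\[
[\beta,\nu]\longmapsto\big(\mu\mapsto e^{-2\pi\mathrm i(\beta,\mu)}\ch L(\nu)(\tau_\mu)\big).
\]

By \cite[Corollary 7.4]{Cr}, the numbers $N_{\nu\nu'}^{\nu''}$ are the fusion rules of the integrable level $p-h^\vee$. Evaluation at a regular element $\exp(2\pi\mathrm i\xi/p)$, with $\xi\in P$, is a character of that fusion ring \cite{Te}. The element $\tau_\mu$ has this form, with $\xi=-q(\mu+\rho)$, and it is regular because $\hat\mu$ is. By \eqref{eq:product}, our map is a ring isomorphism.

The counit of $\mathsf F$ sends $[\la]$ to $\delta_{\la0}$. By unitarity, $\delta_{\la0}=\sum_\mu S_{0\mu}^2x_\la(\mu)$. So the counit corresponds to $f\mapsto\sum_\mu S_{0\mu}^2f(\mu)$, and the handle element corresponds to $\mu\mapsto S_{0\mu}^{-2}$. This gives \eqref{eq:verlinde}.
\end{proof}

\subsection{Comparison with coinvariants}\label{sec:compare}

\begin{proof}[Proof of Theorem \ref{thm:C}]
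(1) By Lemma \ref{lem:low}(1), $\EE_{0,n}(\nu_\bullet)$ is the sheaf of $\g_\out$-coinvariants at the trivial bundle. It surjects onto the sheaf of VOA coinvariants, and the two agree on smooth curves. Both are vector bundles, by Theorem \ref{thm:free} and \cite{ALa}. So they are equal.

(2) By Theorems \ref{thm:free} and \ref{thm:rank}, $\EE(M)$ is a vector bundle in degree zero on the smooth irreducible stack $\mathcal J_{g,n}$. The kernel of $\ev$ is torsion-free, so it suffices to show that it vanishes near one point.

Choose a curve $C_0$ of compact type whose components have genus at most one. Choose $\cF$ so that all $\cF^\alpha$ are nontrivial on each component of genus one. We claim that $\ev$ is injective on $H^0\EE_{\widetilde C}(M\otimes\fA^{\otimes\delta})$. Decompose according to the block of $\A$ at each node.

Suppose that the set of nodes with a non-integral block is nonempty. These nodes form a forest in the dual tree of $C_0$. A leaf of this forest is a component that carries exactly one non-integral weight in each term of Theorem \ref{thm:fact}. By Proposition \ref{prop:coh}, this summand of $\EE$ is zero.

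In the remaining summands, all the modules on $\widetilde C$ are ordinary. There $\ev$ is an isomorphism by Lemma \ref{lem:low}. This proves the claim.

By Theorem \ref{thm:smooth}, $\ev$ is then injective on every infinitesimal neighborhood of $(C_0,\cF)$ in a smooth chart. By Krull's intersection theorem, its kernel vanishes near this point.

(3) By Lemma \ref{lem:nilp}, the characteristic variety of $\VV(M)$ on the stack of unframed bundles lies in the global nilpotent cone. This cone is Lagrangian \cite{Gi}, so $\VV(M)$ is holonomic. Hence $Le^*\VV(M)$ is finite-dimensional, and $\mathcal G=Li^*\VV(M)$ is a holonomic $T$-equivariant complex on the affine space $\cN_1$.

The de Rham cohomology of $\mathcal G$ with support in $e$ is $Le^*\VV(M)[-2\dim\cN_1]$. A regular dominant cocharacter acts on $\cN_1\setminus\{e\}$ with finite stabilizers. By the Gysin sequence, the de Rham cohomology of $\mathcal G$ on this open set has Euler characteristic zero. So $Le^*\VV(M)$ and $\EE(M)$ have the same Euler characteristic, and Theorem \ref{thm:rank} applies.
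\end{proof}

\section{Discussion}

\subsection{Non-simply-laced types}

Theorems \ref{thm:A}, \ref{thm:C} and \ref{thm:rank} hold in every type, at principal and coprincipal levels. We have proved the closed formula \eqref{eq:verlinde} only for simply-laced $\g$, because its proof needs the fusion rules of ordinary modules. In the other types, Liu and Wang \cite[Theorem C]{LW} identify these rules with those of a quantum group. Their result assumes a Kazhdan--Lusztig equivalence at negative level, whose proof they have announced.

\subsection{Other coinvariants}

Feigin and Malikov \cite{FM} attached to admissible $\widehat{\mathfrak{sl}}_2$-modules a $D$-module on parabolic bundles and studied it at general points. This leads to a different fusion algebra, related to $\mathfrak{osp}(1|2)$. The constant term uses instead the bundles on which all the Borel reductions are aligned. We have not determined the generic rank of the full sheaf of coinvariants on $\mathcal J_{g,n}$ for $g\geq2$. Theorem \ref{thm:C} gives only a lower bound for it.

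\subsection{Modular functors}

Theorem \ref{thm:A} provides, in every genus, the bundles, connections, propagation isomorphisms and gluing isomorphisms that enter the definition of a modular functor. They take values in graded vector spaces and have label set $\Prk$. We have not worked out the signs in the symmetry of the gluing isomorphism, nor identified the associated braided category. Formula \eqref{eq:product} suggests that the monodromy is built from the quantum group representation at $e^{\pi\mathrm i/\kappa}$ and a finite Weil representation.

\end{document}
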